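# Almost Quadratically Many Pigeons Are Hard for Res(2)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every constant $\gamma>0$, refuting the pigeonhole principle with $m\le n^{2-\gamma}$ pigeons and $n$ holes in Res(2) requires length $2^{n^{\Omega(\gamma^2)}}$. The same bound holds in Res($k$) for $m\le n^{k/(k-1)-\gamma}$. Earlier lower bounds for these systems needed $m$ to be linear or only slightly superlinear in $n$. The case $m\ge n^2$ remains open.

## 1 Introduction

The pigeonhole principle says that $m>n$ pigeons cannot be placed in $n$ holes without a collision. As $m$ grows, the statement gets weaker and lower bounds get harder to prove. The number of pigeons that a lower bound can tolerate is therefore a standard test of how well a proof system is understood [Razb02].

For resolution this understanding came in three stages. Haken [Hak85] proved an exponential bound for $m=n+1$. Buss and Turán [BT88] extended it to $\exp(\Omega(n^2/m))$, which is exponential for $m\le n^{2-\gamma}$. The range $m\ge n^2$ then resisted for over a decade, until Raz [Raz04] and Razborov [Razb03] handled any number of pigeons.

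Much less is known for Res($k$) [Kra01], the extension of resolution whose lines are $k$-DNF formulas. With polylogarithmic $k$, this system refutes the principle for $m=2n$ in quasipolynomial length [MPW02], so the size of $k$ matters. Atserias, Bonet and Esteban [ABE02] proved an exponential lower bound for Res(2) with linearly many pigeons. Segerlind, Buss and Impagliazzo [SBI04] extended this to $k\le\sqrt{\log n/\log\log n}$, and Razborov [Razb15] to $k\le c\log n/\log\log n$ for a small constant $c$. How many pigeons can be allowed has remained a well-known question, even for $k=2$.

All these bounds for Res($k$) apply a single random restriction. They can be stretched to slightly superlinear $m$, but there is an informal reason why they stop early. A restriction places at most $n$ pigeons, so it satisfies a typical term of width 2 with probability at most about $(n/m)^2$. Once $m$ exceeds $n^{3/2}$, a line with $n$ disjoint terms survives, and such a line is already too wide for the rest of the argument. To our knowledge, no superpolynomial lower bound for Res(2) was known for any $m\ge n^{3/2}$.

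**Our contributions.** We bring Res(2) to the quadratic threshold that Buss and Turán reached for resolution.

**Theorem 1.1 (Informal).** *For $k\ge2$ and constant $\gamma>0$, the pigeonhole principle with $m\le n^{k/(k-1)-\gamma}$ pigeons requires Res($k$) refutations of length $2^{n^{\Omega(\gamma^2)}}$.*

For $k=2$ the bound stays superpolynomial up to some $m=n^{2-o(1)}$. We do not reach $m=n^2$, the most often quoted form of the question.

Our proof loosely resembles the bottleneck argument of Atserias, Bonacina, de Rezende, Lauria, Nordström and Razborov [ABdR+21] for clique formulas, which builds on [RWY02]. Two features appear in both. The first is to study a *pair* of nodes in the proof. The second is to ask that everything that can go wrong be *localized* in a small set, as in their mostly neighbour-dense sets.

Their argument needs regularity, which ensures that no decision is ever undone. We get the same effect in unrestricted proofs by finding the pair through binary search. For a proof of length $S$ this takes only $\log S$ decisions, and all of them can be permanent.

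Each pigeon has a budget of variables that may still be set to zero. Before each decision we fill a few holes, using biased coins that favour the pigeons with small budgets. This localizes every line to a set of pigeons of small weight. The decision then draws heavily on those pigeons only, and a reweighting argument shows that no budget runs out.

Several ingredients are borrowed:

- Restricting to an expander follows [BW01].
- Binary search over the steps of a proof is standard in time-space trade-offs [HN12].
- Individual thresholds for pigeons appear in [Razb03].
- The reweighting is the multiplicative weights method [LW94].
- Lemma 5.4 uses the minimal fragment count of Park and Pham [PP24], which grew out of [ALWZ21].

**Recent developments.** For the binary encoding of the principle, Res($k$) lower bounds are known for any number of pigeons [DGGM24], and stronger ones for linearly many [Pan26]. These do not transfer to the standard encoding studied here. Garlík, Gryaznov, Ren and Tzameret [GGRT26] prove lower bounds for an algebraic generalization, the weak rank principle. For resolution, the bounds with many pigeons have been extended to sparse graphs [dRNRS25].

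**Paper outline.** Section 2 contains preliminaries, and Section 3 states the lower bound formally. Section 4 defines a property of bipartite graphs and shows that it implies hardness for Res($k$). Section 5 proves that random graphs have this property. Section 6 discusses what remains open.

## 2 Preliminaries

Logarithms are to base 2, and $[n]=\{1,\dots,n\}$.

**Res($k$).** A *term* is a conjunction of literals, and a *$k$-DNF* is a disjunction of terms with at most $k$ literals each. A *Res($k$) refutation* of a CNF formula is a sequence $F_1,\dots,F_S$ of $k$-DNFs that ends in the empty disjunction. Each line is either a clause of the formula, called an *axiom*, or is logically implied by at most two earlier lines. The *length* is $S$. This semantic definition includes all the usual inference rules. We may assume that the axioms are listed first.

**The pigeonhole principle.** The formula $\mathit{PHP}^m_n$ has variables $x_{i,j}$ for $i\in[m]$ and $j\in[n]$. Its clauses are the *pigeon axioms* and the *hole axioms*
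$$\bigvee_{j\in[n]}x_{i,j}\quad(i\in[m]),\qquad\qquad \neg x_{i,j}\vee\neg x_{i',j}\quad(i\ne i'\in[m],\ j\in[n]).$$

**Graphs and states.** Let $\Gamma$ be a bipartite graph between the pigeons $[m]$ and the holes $[n]$. We write $N(P)$ for the set of neighbours of a set $P$ of pigeons. Holes without neighbours are ignored.

An *assignment* is a set of edges with exactly one edge at every hole. It gives $x_{i,j}$ the value 1 if it contains $(i,j)$, and the value 0 otherwise.

A *state* is a set $X$ of edges with at least one edge at every hole. We say that $X$ *falsifies* $F$ if every assignment contained in $X$ makes $F$ false. In that case every state contained in $X$ also falsifies $F$.

To *fix* a hole is to delete from the state all but one of the edges at that hole. For states $Y\subseteq X$, let $\mathrm{loss}_i(X,Y)$ be the number of edges at pigeon $i$ that lie in $X\setminus Y$. Losses add up along a decreasing chain of states, and fixing a hole costs each pigeon at most one edge.

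**Fact 2.1.** *No state falsifies a hole axiom. A state falsifies the $i$th pigeon axiom only if it has no edge at $i$.*

Indeed, every assignment satisfies the hole axioms, and every edge of a state belongs to an assignment contained in that state.

## 3 Many Pigeons Are Hard for Res($k$)

Our main result covers all values of $k$ and $m$ in a single statement.

**Theorem 3.1.** *Let $n$ be sufficiently large, let $m>n$ and $k\ge1$, and put*
$$Q=\frac{n}{m^{1-1/k}},\qquad T=2^{\,k(\log Q)^2/(100\log m)}.$$
*If $Q>1$ and $T\ge2\log m$, then every Res($k$) refutation of $\mathit{PHP}^m_n$ has length greater than $2^{\lfloor T/3\rfloor}$.*

Three choices of parameters are worth spelling out.

1. If $k\ge2$ and $m\le n^{k/(k-1)-\gamma}$, then $Q\ge n^{\gamma/2}$ and $\log m\le2\log n$. Hence $T\ge n^{\gamma^2/400}$, which gives Theorem 1.1.
2. If $k=2$ and $m\le n^2/2^{30\sqrt{\log n\log\log n}}$, then $T\ge\log^2n$, so the bound is superpolynomial.
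3. If $m=2n$ and $k\le\log n/(1000\log\log n)$, then $T\ge n^{1/(500k)}\ge\log^2n$. This recovers the range of $k$ in [Razb15] up to the constant.

The proof is given in Section 5 and rests on the general argument of Section 4.

## 4 Localizability Implies Hardness for Res($k$)

Falsifying a line may seem to require deleting edges at a great many pigeons. We want to say that only the deletions at a few pigeons matter.

**Definition 4.1 (Localizing set).** Let $X$ be a state and $I$ a set of pigeons. For a state $Y\subseteq X$, let $Y^I$ consist of $Y$ together with all edges of $X$ at pigeons outside $I$. We say that $I$ *localizes* $F$ in $X$ if $Y^I$ falsifies $F$ whenever $Y\subseteq X$ does.

If $I$ localizes $F$ in $X$, then it does so in every state $X'\subseteq X$, since restoring only edges of $X'$ gives a smaller state.

**Definition 4.2 (Localizable graph).** The graph $\Gamma$ is *$(k,S,\varepsilon,\ell)$-localizable* if the following holds. For every state $X$, every probability distribution $w$ on $[m]$, and every family of at most $S$ $k$-DNFs, there is a state $X'\subseteq X$ such that

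1. $\mathrm{loss}_i(X,X')\le\ell$ for all $i$, and
2. every member of the family is localized in $X'$ by a set $I$ with $w(I)\le\varepsilon$.

The set $I$ depends on the formula, and the sets for different formulas may together cover all pigeons. This does no harm, because we use only one of them at a time.

**Theorem 4.3.** *Let $R\ge1$ and $L\ge0$ be integers, and let $\Lambda>1$ satisfy $\Lambda^{L+1}\ge3m$. Suppose that $\Gamma$ is $(k,2^R,\varepsilon,\ell)$-localizable with $\varepsilon\Lambda\le1/R$ and $\ell\ge k$, and that every pigeon has more than $\ell(3R)^{L+1}$ neighbours. Then every Res($k$) refutation of $\mathit{PHP}^m_n$ has length greater than $2^R$.*

The rest of this section proves the theorem. Suppose that $F_1,\dots,F_S$ is a refutation with $S\le2^R$, and that its axioms are $F_1,\dots,F_s$.

A *ranking* gives each pigeon a rank $\rho_i\in\{0,\dots,L\}$. The *unit* of pigeon $i$ is
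$$u_i=\ell(3R)^{L-\rho_i},$$
so $u_i\ge\ell$. Given a ranking and a state $X$, call a line *$c$-cheap* in $X$ if it is falsified by some state $Y\subseteq X$ with $\mathrm{loss}_i(X,Y)\le c\,u_i$ for all $i$.

For $0\le t\le R$, call a pair $(a,b)$ of positions *$t$-useful* if there are a state $X$ and a ranking $\rho$ such that:

- **(U1)** $s\le a<b\le S$ and $b-a\le2^{R-t}$;
- **(U2)** none of $F_1,\dots,F_a$ is $(3R-2t)$-cheap in $X$;
- **(U3)** $X$ falsifies one of $F_1,\dots,F_b$;
- **(U4)** $\sum_i\Lambda^{\rho_i}\le(1+1/R)^t\,m$.

We prove the following two lemmas below.

**Lemma 4.4.** *For every $t\le R$ there is a $t$-useful pair.*

**Lemma 4.5.** *There is no $R$-useful pair.*

They contradict each other, so the refutation cannot exist, and Theorem 4.3 follows.

*Proof of Lemma 4.4.* We use induction on $t$. For $t=0$, let $X$ contain all edges, let all ranks be 0, and take the pair $(s,S)$. Every pigeon has more than $3R\,u_i$ edges, so (U2) follows from Fact 2.1. The last line is empty, which gives (U3). Conditions (U1) and (U4) are clear.

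Now let $t<R$, and let $(a,b)$ be $t$-useful with witnesses $X$ and $\rho$. Put $c=3R-2t$. Apply Definition 4.2 to $X$, to the lines of the refutation, and to the distribution with $w_i$ proportional to $\Lambda^{\rho_i}$. The resulting state $X'$ costs pigeon $i$ at most $\ell\le u_i$ edges. Therefore
$$\text{none of }F_1,\dots,F_a\text{ is }(c-1)\text{-cheap in }X'.\tag{4.1}$$
Let $d=\lfloor(a+b)/2\rfloor$. Then $d<b$, and both $d-a$ and $b-d$ are at most $2^{R-t-1}$.

**Case 1 (none of $F_1,\dots,F_d$ is $(c-2)$-cheap in $X'$).** The pair $(d,b)$ is $(t+1)$-useful, with witnesses $X'$ and $\rho$.

**Case 2 (some $F_j$ with $j\le d$ is $(c-2)$-cheap in $X'$).** By (4.1) we have $j>a$, and so $a<d$. Let $Y\subseteq X'$ witness that $F_j$ is $(c-2)$-cheap. Let $I$ localize $F_j$ in $X'$ with $w(I)\le\varepsilon$, and put $X''=Y^I$. Then $X''$ falsifies $F_j$, and
$$\mathrm{loss}_i(X',X'')\le(c-2)u_i\ \text{ for }i\in I,\qquad \mathrm{loss}_i(X',X'')=0\ \text{ for }i\notin I.$$

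Obtain $\rho'$ from $\rho$ by raising the rank of every pigeon in $I$ by one. This multiplies $\sum_i\Lambda^{\rho_i}$ by at most $1+\varepsilon\Lambda\le1+1/R$, so (U4) holds for $t+1$. In particular $\Lambda^{\rho'_i}<3m\le\Lambda^{L+1}$, so no rank exceeds $L$. The new units are $u'_i=u_i/(3R)$ for $i\in I$ and $u_i'=u_i$ otherwise.

It remains to check (U2). Let $Z\subseteq X''$ be a state with $\mathrm{loss}_i(X'',Z)\le(c-2)u'_i$ for all $i$. For $i\notin I$ we have $\mathrm{loss}_i(X',Z)\le(c-2)u_i$. For $i\in I$, since $c\le3R$,
$$\mathrm{loss}_i(X',Z)\le(c-2)u_i+\frac{(c-2)u_i}{3R}\le(c-1)u_i.$$
By (4.1), $Z$ falsifies none of $F_1,\dots,F_a$. Thus $(a,d)$ is $(t+1)$-useful, with witnesses $X''$ and $\rho'$. ∎

*Proof of Lemma 4.5.* Suppose that $(a,b)$ is $R$-useful with witnesses $X$ and $\rho$. Then $b=a+1$, and no line before $F_b$ is $R$-cheap in $X$. In particular $X$ falsifies no such line, so by (U3) it falsifies $F_b$.

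The line $F_b$ is not an axiom, since $b>s$. It is not a tautology either, since $X$ contains an assignment. Hence it is implied by two earlier lines $G$ and $G'$, which may coincide.

As $X$ does not falsify $G$, some assignment contained in $X$ satisfies a term of $G$. Fix the at most $k$ holes mentioned in that term according to this assignment, and call the resulting state $Y$. Every assignment contained in $Y$ makes $G$ true and $F_b$ false, so it makes $G'$ false. Moreover,
$$\mathrm{loss}_i(X,Y)\le k\le\ell\le R\,u_i\quad\text{for all }i.$$
Thus $G'$ is $R$-cheap in $X$, a contradiction. ∎

## 5 Random Graphs Are Localizable

Call $\Gamma$ a *$(\Delta,h,r)$-expander* if every pigeon has at most $\Delta$ neighbours, and every set $P$ of at most $r$ pigeons satisfies $|N(P)|\ge(\Delta-h)|P|$. Throughout this section $\Delta,h,r$ are integers with
$$\Delta>h\ge\max\{6,\log(4m)\},\qquad 2\le r\le n/\Delta^2,\qquad n<m.$$

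**Lemma 5.1.** *Let each pigeon choose $\Delta$ holes uniformly and independently, with repetition. With probability at least $2/3$ the resulting graph is a $(\Delta,h,r)$-expander.*

*Proof.* Fix a set of $p\le r$ pigeons and reveal their $\Delta p$ choices in order. Given the previous choices, each one is a repeat with probability at most $\Delta p/n\le1/\Delta$. The probability of $hp$ or more repeats is therefore at most
$$\binom{\Delta p}{hp}\Delta^{-hp}\le(e/h)^{hp}\le2^{-hp}\le(4m)^{-p}.$$
There are at most $m^p$ such sets, and $\sum_{p\ge1}4^{-p}=1/3$. ∎

**Theorem 5.2.** *For all integers $k,R\ge1$, every $(\Delta,h,r)$-expander is $(k,2^R,\varepsilon,\ell)$-localizable with*
$$\varepsilon=\frac{k\,2^{k+3}\,m^{k-1}}{D^k},\qquad \ell=h(R+3),\qquad\text{where }D=\frac{r}{4\Delta^2}.$$

Our main result follows by combining this with Theorem 4.3.

*Proof of Theorem 3.1.* Since $Q^k=n(n/m)^{k-1}<m$, we have $k\log Q<\log m$, and hence $T\le Q^{1/100}$. The assumption $T\ge2\log m$ then shows that $Q$ is large and that $k\le\log m$. Set
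$$R=\lfloor T/3\rfloor,\quad h=\lceil\log(4m)\rceil,\quad\Delta=\lfloor Q^{1/8}\rfloor,\quad r=\lfloor n/\Delta^2\rfloor,\quad\Lambda=Q^{k/4},\quad L=\Big\lfloor\frac{\log(3m)}{\log\Lambda}\Big\rfloor.$$
Then $\Lambda^{L+1}\ge3m$ and $k\le h\le3R$, and $\ell=h(R+3)$ satisfies $k\le\ell\le(3R)^2$.

We have $L+4\le9\log m/(k\log Q)$, and so
$$(3R)^{L+4}\le T^{\,9\log m/(k\log Q)}=Q^{9/100}\le\Delta.$$
It follows that
$$\ell(3R)^{L+1}+h\le(3R)^{L+3}+3R<\Delta.$$
Also $r\ge2$, because $Q\le n$. By Lemma 5.1 there is a $(\Delta,h,r)$-expander $\Gamma$, and in it every pigeon has at least $\Delta-h>\ell(3R)^{L+1}$ neighbours.

Finally, $D\ge n/(8\Delta^4)\ge n/(8\sqrt Q)$ and $m^{k-1}/n^k=Q^{-k}$. Therefore
$$\varepsilon\Lambda\le8k\Big(\frac{16}{\sqrt Q}\Big)^kQ^{k/4}\le\Big(\frac{128}{Q^{1/4}}\Big)^k\le\frac1R.$$
By Theorem 5.2, all hypotheses of Theorem 4.3 hold. ∎

We now prove Theorem 5.2. Fix an expander $\Gamma$ and a distribution $w$. Give each edge $e$ at pigeon $i$ the *bias*
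$$\mu(e)=D\Big(w_i+\frac1m\Big),$$
and write $\mu(u)=\prod_{e\in u}\mu(e)$ for a set $u$ of edges.

The *load* of a hole is the sum of the biases of its edges in $\Gamma$. A hole is *crowded* if its load exceeds $1/(2\Delta)$. The loads sum to at most $2D\Delta$, so at most $4D\Delta^2=r$ holes are crowded. We fix these holes deterministically, using expansion, and then fix some of the others at random.

**Lemma 5.3.** *Let $X$ be a state and $J$ a set of at most $r$ holes. All holes in $J$ can be fixed so that no pigeon loses more than $2h$ edges.*

*Proof.* Let $P$ be the set of pigeons with more than $2h$ neighbours in $J$. Put $p=\lfloor|J|/h\rfloor+1$, and note that $p\le r$. If $P$ had a subset $P'$ of size $p$, then
$$(\Delta-h)p\le|N(P')|\le|J|+(\Delta-2h)p.$$
This would give $hp\le|J|$, which is false. Hence $|P|<r$.

By expansion and Hall's theorem, we can give each pigeon of $P$ a set of $\Delta-h$ of its neighbours so that these sets are disjoint. If a hole $j\in J$ was given to $i$ and $(i,j)\in X$, fix $j$ to that edge. Fix the other holes of $J$ arbitrarily. A pigeon in $P$ loses at most $h$ edges, and any other pigeon loses at most $2h$. ∎

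For the random step, let $X$ be a state in which every crowded hole has exactly one edge. Call a hole *open* if it has at least two edges in $X$. Independently for each open hole, pick each of its edges $e\in X$ with probability $\mu(e)$, and pick nothing with the remaining probability. Let $\sigma$ be the set of picked edges, and let $X_\sigma$ be the state obtained by fixing their holes to them.

**Lemma 5.4.**

1. *With probability at least $3/4$, every pigeon satisfies $\mathrm{loss}_i(X,X_\sigma)\le h$.*
2. *For every $k$-DNF $F$, with probability at least $7/8$ some set $I$ with $w(I)\le\varepsilon$ localizes $F$ in $X_\sigma$.*

*Proof.* Each open hole is fixed with probability at most $1/(2\Delta)$. A given pigeon therefore has $h$ or more of its neighbours fixed with probability at most $\Delta^h(2\Delta)^{-h}\le1/(4m)$. A union bound proves the first part.

For the second part, call a set $v\subseteq X$ of at most $k$ edges at distinct open holes a *certificate* if every assignment in $X$ that contains $v$ satisfies $F$. Every assignment in $X$ that satisfies $F$ contains a certificate: take its edges at the open holes mentioned in a satisfied term.

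A *fragment* is a set $v\setminus\sigma$, where $v$ is a certificate and $v\cup\sigma$ has at most one edge at each hole. Let $\mathcal M(\sigma)$ be the family of fragments that are minimal under inclusion. An assignment in $X_\sigma$ satisfies $F$ if and only if it contains a member of $\mathcal M(\sigma)$. Let $I$ be the set of pigeons that have an edge in some member of $\mathcal M(\sigma)$.

*The set $I$ localizes $F$ in $X_\sigma$.* Suppose that a state $Y\subseteq X_\sigma$ falsifies $F$. No $u\in\mathcal M(\sigma)$ is contained in $Y$, since it would extend to an assignment in $Y$ that satisfies $F$. So each such $u$ has an edge outside $Y$. That edge belongs to a pigeon of $I$, and hence it also lies outside $Y^I$. Thus $Y^I$ contains no member of $\mathcal M(\sigma)$, and it falsifies $F$.

*The minimal fragments have small total bias.* We claim that
$$\mathbb E\Big[\sum_{u\in\mathcal M(\sigma)}\mu(u)\Big]\le2^k.\tag{5.1}$$
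Let $u\in\mathcal M(\sigma)$ and put $\tau=\sigma\cup u$. Then $\tau$ is a possible outcome of the sampling. Write $\Pr[\sigma]$ and $\Pr[\tau]$ for the probabilities of these two outcomes. They differ only at the holes of $u$, so
$$\Pr[\sigma]\,\mu(u)\le\Pr[\tau].$$

The set $\tau$ contains a certificate. Let $v_\tau$ be the first such certificate in some fixed order. Then $v_\tau\setminus\sigma$ is a fragment contained in $u$, so by minimality it equals $u$. In particular $u\subseteq v_\tau$. Given $\tau$, there are thus at most $2^k$ choices for $u$, and $u$ determines $\sigma=\tau\setminus u$. Summing over $\tau$ proves (5.1).

*The set $I$ has small weight.* If $u\in\mathcal M(\sigma)$ has an edge at pigeon $i$, then that edge has bias at least $Dw_i$. Each of its at most $k-1$ other edges has bias at least $D/m$, and $D/m\le1$. Hence
$$\mu(u)\ge Dw_i\,(D/m)^{k-1}.\tag{5.2}$$
Each fragment involves at most $k$ pigeons, so
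$$w(I)\le\frac{k\,m^{k-1}}{D^k}\sum_{u\in\mathcal M(\sigma)}\mu(u).$$
By (5.1) and Markov's inequality, the sum is at most $2^{k+3}$ with probability at least $7/8$. In that case $w(I)\le\varepsilon$. ∎

*Proof of Theorem 5.2.* Let a state and a family of at most $2^R$ $k$-DNFs be given. First fix the crowded holes using Lemma 5.3.

Call a member of the family *pending* if no set of weight at most $\varepsilon$ localizes it in the current state. By the observation after Definition 4.1, a formula that is not pending never becomes pending when the state shrinks.

Apply the random step. By the second part of Lemma 5.4 and Markov's inequality, with probability at least $3/4$ at most half of the pending formulas remain pending. By the first part, there is an outcome for which this happens and no pigeon loses more than $h$ edges. Choose such an outcome and repeat.

After $R+1$ steps no formula is pending. Each pigeon has lost at most $2h+h(R+1)=\ell$ edges in total. ∎

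## 6 Concluding Remarks

We have shown that the pigeonhole principle is exponentially hard for Res(2) with up to $n^{2-\gamma}$ pigeons, and for Res($k$) with up to $n^{k/(k-1)-\gamma}$ pigeons.

The main open problem is to reach and pass $m=n^2$ for Res(2). The number of pigeons limits our argument chiefly through (5.2). There one edge of a term benefits from the adaptive weights, while the other $k-1$ edges receive only the uniform bias $D/m$.

The following informal example suggests that this limit is inherent in Definition 4.2. Pair up the edges of $\Gamma$ at random, and take the disjunction of the resulting terms. For $m\gg n^2$, a fixed assignment is unlikely to satisfy any of them. Falsifying the formula, however, means deleting an edge from nearly every pair. A proof for larger $m$ may therefore need states that can carry such sparse constraints without deleting edges.

A second question is whether our range of $m$ extends to the functional principle, in which a pigeon may occupy only one hole. Our assignments can give several holes to the same pigeon, so the proof does not apply to it.

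Finally, we have not tried to optimize the exponent. Is the true complexity in Res(2) as large as $2^{n^{\Omega(\gamma)}}$, in analogy with the bound of Buss and Turán?
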